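\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Comparing Dedekind Finite Cardinals]{Comparing Dedekind Finite Cardinals Without Large Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From an arbitrary model $V$ of ZFC we obtain a model $N\supseteq V$ of ZF + ``there is an infinite \textsc{Dedekind} finite set'' + ``any two \textsc{Dedekind} finite sets are comparable''. In $N$ the \textsc{Dedekind} finite cardinals form a nonstandard model of true arithmetic. This removes the inaccessible cardinal from \textsc{Sageev}'s answer to a question of \textsc{Tarski}. In outline: adjoin injections between \textsc{Dedekind} finite sets in the direction chosen by an invariant ultrafilter; adjoin infinite sequences of independent copies of all new objects, linked so that almost all copies agree on any given finite set; and generate $N$ from a generic copy of the resulting structure.
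\end{abstract}

\maketitle

In \cite{Sageev}, \textsc{Gershon Sageev} built a model of ZF in which there are infinite \textsc{Dedekind} finite sets, i.e., infinite sets into which $\omega$ does not inject, and in which the cardinals of the \textsc{Dedekind} finite sets are linearly ordered and form a nonstandard model of arithmetic. His work addresses \textsc{Tarski}'s question whether one infinite \textsc{Dedekind} finite set must give rise to two incomparable ones. It uses an inaccessible cardinal. To our knowledge it has been open since 1981 whether a large cardinal is needed.

We prove that none is needed.

\begin{theorem}\label{main}
Suppose that $V$ is a ground model of $\mathrm{ZFC}$ and that $\lambda$ is an infinite cardinal of $V$. Some generic extension of $V$ has an inner model $N\supseteq V$ of $\mathrm{ZF}$, with the same subsets of $\lambda$ as $V$, in which
\begin{enumerate}[a)]
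\item there is an infinite \textsc{Dedekind} finite set;
\item of any two \textsc{Dedekind} finite sets, one injects into the other;
\item the \textsc{Dedekind} finite cardinals, with cardinal addition and multiplication, form a proper elementary extension of $(\omega,+,\cdot)$.
\end{enumerate}
If $V$ satisfies $\mathrm{GCH}$, then $N$ and $V$ have the same alephs.
\end{theorem}

So ZF + a) + b) + c) is equiconsistent with ZF.

The obstacle to adding all required injections is that these, with their symmetric images, make up new \textsc{Dedekind} finite sets, which call for further injections. We overcome it with a \emph{linking} device resembling that of \textsc{Moti Gitik} and \textsc{Peter Koepke} \cite{GK}. They adjoin many eventually independent subsets of $\aleph_\omega$ which, on each interval $[\aleph_n,\aleph_{n+1})$, are all read off from a small stock of sets. Such a family is globally large and locally small. Here ``small'' will mean finite. Each new object is accompanied by an infinite sequence of independent copies, almost all of which agree on any given finite set. The sequence makes the new sets \textsc{Dedekind} infinite, and the local agreement keeps the old sets \textsc{Dedekind} finite. As in \cite{GK}, the final model is generated by fuzzified \textsc{Cohen} sets and is analysed through mild extensions of $V$.

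Several further ingredients are borrowed. Adjoining comparison maps generically is \textsc{Sageev}'s strategy. Measuring a \textsc{Dedekind} finite set by counting over finite supports, and the connection with arithmetic, go back to \textsc{Erik Ellentuck} (see \cite{Ellentuck}). The passage from a \textsc{Ramsey} theorem to invariant ultrafilters follows \textsc{Halpern} \cite{Halpern} and \textsc{Blass} \cite{Blass}. Our representation of a structure by sets of \textsc{Cohen} sets is that of \textsc{Jech} and \textsc{Sochor} (see \cite{Jech}), whose effect on \textsc{Dedekind} finite sets was studied by \textsc{Pincus} \cite{Pincus}.

\section{The frames}

In this section we work in $V$ and build a class of structures with amalgamation.

\begin{definition}
A \emph{frame} is a finitely generated, possibly empty, first-order structure $D$ of the following form.
\begin{enumerate}[a)]
\item $D$ is wellordered by $<$ and is compact in the order topology. It consists of a finite set $\pt(D)$ of \emph{points}, followed by \emph{operators}. Unary predicates assign a \emph{kind} to each operator, and each kind has a \emph{stage} in $\omega\setminus\{0\}$.
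\item Unary functions assign to each operator $s$ finitely many \emph{parameters} and, for some kinds, \emph{children} $s(0),s(1),\ldots$. These are points or operators of smaller stage.
\item Each operator $s$ has an \emph{action}, consisting of countably many relations and partial functions on $\pt(D)$. Formally, $s$ is an additional first argument of these. Every function returns its first argument wherever no value is specified.
\item Every finitely generated substructure is clopen.
\end{enumerate}
\end{definition}

From now on ``substructure'' means finitely generated substructure, and $\langle F\rangle$ is the substructure generated by $F$. By compactness, the substructures of a frame are exactly the clopen subsets which are closed under the functions. They are frames, and the intersection of two of them is again one. Only $<$ depends on two operator arguments. Hence the union of two substructures with the same points is a substructure, and so is $P\cup\pt(D)$ for every substructure $P\subseteq D$.

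We define recursively classes of frames $\K_0\subseteq\K_1\subseteq\cdots$, closed under isomorphisms and substructures. $\K_0$ consists of the finite linear orders, regarded as frames without operators.

A \emph{point extension} of $P\in\K_n$ is a frame $B\in\K_n$ which has $P$ as a substructure and has the same operators. Let $\Ext(P)$ be the set of isomorphism types of point extensions over $P$. An embedding $e:P\to P'$ induces a map
\[ \Ext(P')\to\Ext(P),\qquad B\mapsto e[P]\cup\pt(B). \]
Write $e^*\X$ for the preimage of $\X\subseteq\Ext(P)$. A system of proper filters $\mathcal F_P$ on the sets $\Ext(P)$ is \emph{coherent} if $\X\in\mathcal F_P$ implies $e^*\X\in\mathcal F_{P'}$ for all $e:P\to P'$. Along with $\K_n$ we shall choose a coherent system of ultrafilters $(\U_P\mid P\in\K_n)$.

A \emph{weight} on $P$ is a function $c:\Ext(P)\to\omega$. For a point extension $B$ of $P$ it determines the finite set
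\[ Y_c(B)=\{(E,i)\mid E\text{ is a substructure},\ P\subseteq E\subseteq B,\ i<c(E)\}. \]

Suppose that $\K_n$ and its ultrafilters are given. Fix a finite generating tuple for each isomorphism type in $\K_n$. An operator is \emph{over $P$} if its parameters are the image of that tuple under an embedding of $P$. We then identify $P$ with its image.

\begin{definition}\label{kinds}
The kinds of stage $n+1$ are the following, taken up to isomorphism.
\begin{enumerate}[a)]
\item A \emph{comparison kind} is a triple $(P,c,d)$, where $c,d$ are weights on $P\in\K_n$ with $c(P)=d(P)=0$, such that $|Y_d(B)|-|Y_c(B)|$ either equals $0$ for $\U_P$-almost all $B$ or tends to $+\infty$ along $\U_P$.

An operator of this kind is \emph{correct} in $D$ if it is over $P$ and its action codes an injection
\[ f:Y_c(P\cup\pt(D))\to Y_d(P\cup\pt(D)), \]
which in the first case has to be a bijection. Here $f(E,i)=(E',j)$ is coded by a relation, indexed by $i,j$, between the increasing enumerations of $\pt(E)$ and $\pt(E')$, by functions indexed by $i$ which compute the second tuple from the first, and by functions indexed by $j$ which compute the first from the second.

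\item A \emph{linking kind} is a pair $(P,Q)$, where $P$ is a substructure of $Q\in\K_n$, the set $Z=Q\setminus P$ is a nonempty interval of operators, and $P$ and $\max Z$ generate $Q$.

An operator $q$ of this kind is over $P$, has children and has empty action. It is \emph{correct} in $D$ if the following hold.

\emph{(Independence property)} $P$ and $q(i)$ generate a copy $P\cup Z_i$ of $Q$ over $P$, with $Z_i$ corresponding to $Z$ and $q(i)=\max Z_i$. Moreover $Z_0<Z_1<\cdots<q$, all in the same gap of $P$.

\emph{(Linking property)} There is $k$ such that for all $i\geqslant k$ the order isomorphism $Z_k\to Z_i$, extended by the identity on $P\cup\pt(D)$, is an isomorphism of substructures.
\end{enumerate}
$\K_{n+1}$ is the class of frames all of whose operators are of stage $\leqslant n+1$ and are correct.
\end{definition}

The correctness of $s$ depends only on $\langle s\rangle\cup\pt(D)$, and it passes to substructures containing $s$. For a comparison operator this is because every such substructure $D'$ satisfies
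\begin{equation}\tag{$*$}
y\in Y_c(P\cup\pt(D'))\iff f(y)\in Y_d(P\cup\pt(D')).
\end{equation}

We call the sets $Z_i=Z_i(q)$ the \emph{blocks} of $q$, and the sets
\[ Z^k(q)=\{q\}\cup\bigcup_{i\geqslant k}Z_i(q) \]
its \emph{tails}. Since $\langle q\rangle=P\cup Z^0(q)$ is clopen, $q$ is the supremum of its blocks, its tails form a base of clopen neighbourhoods, and almost all of them are intervals of $D$. Points and comparison operators are isolated.

\begin{definition}
A \emph{$\K_n$-complex} is a compact wellorder $C$ covered by finitely many members of $\K_n$, its \emph{cells}, such that the cells are clopen suborders of $C$, all points precede all operators, and any two cells intersect in a common substructure. A \emph{completion} is a member of $\K_n$ which extends the order $C$ by finitely many points and has every cell as a substructure.
\end{definition}

A $\K_0$-complex is its own completion. The next three lemmas carry the recursion from $n$ to $n+1$.

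\begin{lemma}\label{completion}
Suppose that all $\K_n$-complexes have completions. Then every $\K_{n+1}$-complex has a completion $D^*$. If $R\in\K_n$ is a substructure of some cell and $\X\in\U_R$, we can arrange that $R\cup\pt(D^*)\in\X$.
\end{lemma}

\begin{proof}
Call the operators of stage $n+1$ in the complex $C$ \emph{top} operators. There are finitely many, since each must be among the generators of its cell. For a cell $D$ let $D^k\in\K_n$ be generated by the points of $D$, its generators of stage $\leqslant n$, the parameters of its top operators, their children of index $\leqslant k$, and, in the cell concerned, $R$. Let $W_k$ consist of all top operators and all their blocks of index $>k$.

(1) For all large $k$ and all cells $D$ we have $D^k=D\setminus W_k$.\\
\emph{Proof}. Clearly $D\setminus W_k\subseteq D^k$. Choose $m$ such that the tails $Z^m(q)$ of the top linking operators are pairwise disjoint and each misses the cells not containing $q$. The union of the $D^m$ is closed and contains no top operator, so it misses $W_k$ for large $k$. The blocks with index in $(m,k]$ miss $W_k$ as well. \emph{qed}(1)

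Fix such a $k$, so large that the linking property holds from $k$ on for all top linking operators in all cells. By (1) the $D^k$ form a $\K_n$-complex. Let $B_0$ be a completion of it.

Let $s$ be a top comparison operator, of kind $(P,c,d)$. The cells $D$ containing $s$ carry injections $f_D:Y_c(P\cup\pt(D))\to Y_d(P\cup\pt(D))$. The domains of $f_D$ and $f_{D'}$ meet in $Y_c(P\cup\pt(D\cap D'))$, and likewise for the codomains. Hence, by $(*)$ for $D\cap D'$, the union $f_s$ of the $f_D$ is an injection which satisfies $(*)$ for each of these cells. Let $I_s$ be its domain and $J_s$ the union of the codomains. In the bijective case $f_s$ is onto $J_s$.

By coherence, $\U_{B_0}$-almost all point extensions $B$ of $B_0$ satisfy $R\cup\pt(B)\in\X$ and, for each such $s$,
\[ |Y_c(P\cup\pt(B))\setminus I_s|\leqslant|Y_d(P\cup\pt(B))\setminus J_s|, \]
with equality in the bijective case. Fix such a $B$. Extend each $f_s$ by an injection between the two displayed sets. This preserves $(*)$ for the cells.

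Put $D^*=B\cup W_k$, with order, parameters and children as in the complex. Let each top comparison operator act by the extension of $f_s$. For each top linking operator $q$ and $i>k$, let $Z_i(q)$ act on $\pt(B)$ exactly as $Z_k(q)\subseteq B$ does.

Every cell is a substructure of $D^*$, by $(*)$ and by the choice of $k$. So $D^*$ is a frame. The operators of $B$ and the top operators are correct in $D^*$. The remaining ones are correct since, for $q$ over $P$ and $i>k$, the substructure $P\cup Z_i(q)\cup\pt(B)$ is isomorphic to $P\cup Z_k(q)\cup\pt(B)\subseteq B$.
\end{proof}

We use the following theorem of \textsc{Hubi\v cka} and \textsc{Ne\v set\v ril} (\cite{HN}; see also \cite{EHN}). \emph{Fix a language with relation and function symbols. For any finite linearly ordered structures $A,B$ there is a finite linearly ordered structure $C$ such that every $2$-colouring of the substructures of $C$ isomorphic to $A$ is constant on those within some substructure isomorphic to $B$.} It does not matter below whether the functions of $C$ are total or partial.

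\begin{lemma}\label{ramsey}
Suppose that all $\K_n$-complexes have completions.
\begin{enumerate}[a)]
\item $\K_n$ has disjoint amalgamation, also over the empty frame.
\item Let $e_1,\ldots,e_l:A\to B$ be embeddings in $\K_n$, $l\geqslant1$. There are $C\in\K_n$ and finitely many embeddings $h:B\to C$ such that every $2$-colouring of the embeddings $A\to C$ is constant on $\{he_1,\ldots,he_l\}$ for one of these $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $D_1\cap D_2=P$ be a common substructure. Each $D_i\setminus P$ is a finite union of compact intervals. In each gap of $P$ put the part of $D_1$ before that of $D_2$, treating points and operators separately. This gives a complex, which we complete.

b) We may assume $A\neq\emptyset$. The first step reduces to finite structures.

(1) $A$ and $B$ can be partitioned into finitely many clopen intervals, the \emph{pieces}, such that each $e_j$ maps pieces onto pieces and no piece contains both points and operators.\\
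\emph{Proof}. The $e_j$ are homeomorphisms onto clopen sets, so they preserve \textsc{Cantor-Bendixson} ranks. They also preserve tails. We remove pieces successively, leaving clopen remainders $A',B'$ with $e_j^{-1}[B']=A'$ for all $j$. Let $\rho$ be the largest rank in $B'$; it is attained finitely often. If $\rho=0$, finish with singletons. Otherwise take $k$ such that the tails $Z^k(q)$ of the $q\in B'$ of rank $\rho$ are pairwise disjoint intervals of $B$ inside $B'$, and each misses those $e_j[A]$ which do not contain $q$. Remove these from $B'$, and remove the $Z^k(q)$ for $q\in A'$ of rank $\rho$ from $A'$. The largest rank drops. \emph{qed}(1)

Let $B^\flat$ be the ordered set of pieces of $B$. Call a set of pieces \emph{good} if its union is a substructure of $B$. Equip $B^\flat$ with functions which, given a tuple, enumerate the least good set containing it. Add relations which record, on the increasing enumeration of a good set, the isomorphism type of its union together with its partition. The nonempty substructures of $B^\flat$ are then exactly the nonempty good sets. The $e_j[A]$ yield copies of a single structure $A^\flat$.

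Take $C^\flat$ for $A^\flat,B^\flat$ from the quoted theorem. Two copies of $B^\flat$ in $C^\flat$ meet in a set which is good in both and has the same recorded type in both. Discard the vertices lying in no copy of $B^\flat$. Replace each remaining vertex by a wellorder of the type of the piece it represents, and move all points to the front, keeping their order. Each copy of $B^\flat$ becomes a copy of $B$. As isomorphisms of wellorders are unique, these copies form a complex. Let $C$ be a completion, and let the $h$ be the embeddings onto the cells. A colouring of embeddings $A\to C$ induces a colouring of the copies of $A^\flat$ inside copies of $B^\flat$, and b) follows.
\end{proof}

\begin{lemma}\label{ultra}
There is a coherent system of ultrafilters on $\K_0$. If all $\K_n$-complexes have completions, every coherent system of ultrafilters on $\K_n$ extends to one on $\K_{n+1}$.
\end{lemma}

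\begin{proof}
For $\K_0$ start with the trivial filters. For $P\in\K_{n+1}$ start with the filter generated by the pullbacks of the $\U_R$, where $R\in\K_n$ is a substructure of $P$. These $R$ form a directed family, so the filter is proper by Lemma \ref{completion} for the complex with the single cell $P$. In either case extend to a maximal coherent system $(\mathcal F_P)$, and call complements of members of $\mathcal F_P$ null.

Assume that neither $\X\subseteq\Ext(A)$ nor its complement $\X'$ lies in $\mathcal F_A$. By maximality, adjoining all sets $e^*\X$ makes some filter improper, and the same holds for $\X'$. By joint embedding there are $B$ and $e_1,\ldots,e_l:A\to B$ such that both $\bigcap_je_j^*\X$ and $\bigcap_je_j^*\X'$ are null. Take $C$ and the embeddings $h$ from Lemma \ref{ramsey} b). Any $D\in\Ext(C)$ colours each $e:A\to C$ according to whether $D\in e^*\X$. So $D$ lies in the pullback of one of the two null sets along one of the $h$. Thus $\Ext(C)$ is null. Contradiction.
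\end{proof}

This completes the recursion. Set $\K=\bigcup_n\K_n$.

\section{The forcing}

Let $\theta\geqslant\lambda$ be a cardinal bounding the size of the language and the number of isomorphism types in $\K$. Then $|\Ext(P)|\leqslant\theta$ for all $P$. Throughout, $\theta^+$ is computed in $V$.

Let $H$ be $V$-generic for $\mathrm{Col}(\omega,\theta)$. In $V[H]$, the class $\K$ is a hereditary class of finitely generated structures in a countable language, with countably many types, joint embedding and amalgamation. By \textsc{Fra\"iss\'e}'s theorem \cite[Theorem 7.1.2]{Hodges} there is a countable structure $M\in V[H]$, unique up to isomorphism, such that
\begin{itemize}
\item[--] the finitely generated substructures of $M$ are, up to isomorphism, the members of $\K$;
\item[--] isomorphisms between them extend to automorphisms of $M$.
\end{itemize}
In particular, if $P\subseteq M$ is a substructure of $D\in\K$, then $D$ embeds into $M$ over $P$. We take $\omega$ as the universe of $M$. Automorphisms of $M$ are understood to lie in $V[H]$, and $\Aut(M/P)$ is the pointwise stabiliser of $P$.

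Let $\mathbb C\in V$ be the finite support product of $\omega$ copies of
\[ \{p\mid p\text{ is a partial function }\theta^+\times\theta^+\to2,\ |p|\leqslant\theta\}. \]
Let $(A_a\mid a\in M)$ be $\mathbb C$-generic over $V[H]$, and write $V[G]$ for the whole extension. We think of $A_a:\theta^+\times\theta^+\to2$ as a matrix with $\theta^+$ pairwise distinct rows.

\section{Fuzzifying the $A_a$}

For an injection $u:\theta\to\theta^+$ in $V$ define the \emph{slice} $A_a^u:\theta\times\theta^+\to2$ by $A_a^u(\xi,\zeta)=A_a(u(\xi),\zeta)$. We forget the enumeration of the rows and keep only
\[ \tilde a=\{A_a^u\mid u\in V\}. \]
These sets are pairwise disjoint. Let $\tilde M$ be the copy of $M$ on $\{\tilde a\mid a\in M\}$.

For a finite tuple $F$ of distinct elements of $M$, a \emph{code on $F$} is a tuple $z$ consisting of one slice $A_a^{u_a}$ for each $a$ in $F$. It is generic over $V[H]$ for the forcing $\mathbb C_F\in V$ of partial functions $F\times\theta\times\theta^+\to2$ of size $\leqslant\theta$. This forcing is $<\theta^+$-closed in $V$.

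\section{The symmetric submodel}

We use a predicate for $V$ in all definitions, and set
\[ N=\mathrm{HOD}^{V[G]}\Big(V\cup\{\tilde M\}\cup\bigcup_{a\in M}\tilde a\Big). \]
This is a model of ZF which contains $\tilde M$. Finitely many slices are definable from one code and an element of $V$. So each element of $N$ is definable from $\tilde M$, a code, and an element of $V$.

By reflection there is a single class function $\Phi$, definable in $V[G]$ from $\tilde M$, such that the sets definable from $\tilde M$, a given tuple $x$ and elements of $V$ are exactly the $\Phi(v,x)$ with $v\in V$.

Permutations in $V$ of the rows of finitely many $A_a$ induce automorphisms of $\mathbb C$ which fix the names of all $\tilde a$ and of $\tilde M$. A condition mentions at most $\theta$ rows, so its rows outside finitely many given slices can be moved away from those of any other condition. Hence:
\begin{itemize}
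\item[($\dagger$)] If a condition forces over $V[H]$ a statement about elements of $V$, $\tilde M$, finitely many $\tilde a$ and finitely many slices, then so does its restriction to the rows of those slices.
\end{itemize}

The \emph{type} of a finite tuple $b$ of $M$ over $F$ is the isomorphism type of $\langle F,b\rangle$ with $F$ and $b$ marked. It is represented in $V$.

\begin{lemma}\label{types}
Let $z$ be a code on $F$. For $v\in V$ and finite tuples $b$ of $M$, the truth in $V[G]$ of a formula $\varphi(v,\tilde M,z,\tilde b)$ depends only on $v$ and the type $\tau$ of $b$ over $F$. The resulting relation between $v$ and $\tau$ is definable in $V[z]$.
\end{lemma}

\begin{proof}
For $p\in\mathbb C_F$ let $\Psi(v,\tau,p)$ be the following statement in $V[H]$: for some \textsc{Fra\"iss\'e} limit $M'$ of $\K$ on $\omega$ and some $F',b'$ of type $\tau$ in $M'$, the condition $p$, placed on the coordinates $F'$ and the rows used by $z$, forces the corresponding instance of $\varphi$.

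Any two such triples $(M',F',b')$ are related by a permutation of $\omega$. This induces an automorphism of $\mathbb C$ which matches the names involved. So ``some'' may be replaced by ``all''. By the weak homogeneity of $\mathrm{Col}(\omega,\theta)$, the relation $\Psi$ is definable in $V$. By $(\dagger)$, $\varphi(v,\tilde M,z,\tilde b)$ holds iff $\Psi(v,\tau,p)$ for some $p\subseteq z$.
\end{proof}

Let $X=\pt(\tilde M)$ be the set of points of $\tilde M$.

\begin{lemma}\label{points}
Every set of ordinals in $N$ lies in $V[z]$ for some code $z$. If $z$ is a code on $F$, then the only members of $X$ of the form $\Phi(v,z)$ are the $\tilde b$ with $b\in\pt(\langle F\rangle)$. The set $X$ is infinite and \textsc{Dedekind} finite in $N$.
\end{lemma}

\begin{proof}
The first assertion is immediate from Lemma \ref{types}. If $b\notin\langle F\rangle$, then by disjoint amalgamation some $b'\neq b$ has the same type over $F$. So $\Phi(v,z)=\tilde b$ would imply $\Phi(v,z)=\tilde b'$. It follows that every map $\omega\to X$ in $N$ has finite range. $X$ is infinite because $\K_0\subseteq\K$.
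\end{proof}

Hence $N$ has no new subsets of $\lambda$. Under GCH the forcings $\mathbb C_F$ have size $\theta^+$ and preserve cardinals, so $N$ and $V$ have the same alephs.

\section{Approximating \textsc{Dedekind} finite sets}

Fix a \textsc{Dedekind} finite set $Y$ of $N$, say $Y=\Phi(v_0,z)$ for a code $z$ on $F$. Put $P_0=\langle F\rangle$. A substructure $P$ of $M$ with $P\supseteq P_0$ \emph{supports} $y$ if $y=\Phi(v,z,\tilde b)$ for some $v\in V$ and some tuple $b$ from $P$. We eliminate from the definitions of elements of $Y$ first the slices and then the operators.

\begin{lemma}\label{slices}
Every $y\in Y$ has a support.
\end{lemma}

\begin{proof}
Call a code \emph{fresh} if it shares no row with $z$. We can write $y=\Phi(v,z,w)$ for a fresh code $w$ on some $F'$. For fresh codes $w'$ on $F'$ put $y(w')=\Phi(v,z,w')$. By $(\dagger)$, statements about $y(w')$, or about $y(w')$ and $y(w'')$ for codes with disjoint rows, are decided over $V[H][z]$ by conditions on those rows. By permuting rows, it does not matter which rows they are.

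Take $p_0\subseteq w$ forcing $y(w)\in Y$. Call $p\in\mathbb C_{F'}$ \emph{stable} if $(p,p)$ forces $y(w')=y(w'')$ for disjoint fresh $w',w''$.

(1) The stable conditions are dense below $p_0$.\\
\emph{Proof}. Let $p\supseteq p_0$. By genericity there are pairwise disjoint fresh codes $w_i\supseteq p$, $i<\omega$, whose rows are selected by a sequence in $V$. They are uniformly definable from a single code. So $(y(w_i)\mid i<\omega)$ is a sequence in $N$ of elements of $Y$, and $y(w_i)=y(w_j)$ for some $i\neq j$. Let $(p',p'')$ force this, with $p',p''\supseteq p$. For any two fresh codes extending $p'$, genericity provides a third, disjoint from both, which extends $p''$. Thus $p'$ is stable. \emph{qed}(1)

So some $p\subseteq w$ is stable. Comparing with a third code once more, we see that $y$ is the common value of $y(w')$ for all fresh codes $w'\supseteq p$ on $F'$. This defines $y$ from $v$, $p$, $\tilde M$, $z$ and the $\tilde a$ for $a$ in $F'$.
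\end{proof}

By Lemma \ref{types}, the rule $g\cdot\Phi(v,z,\tilde b)=\Phi(v,z,\widetilde{gb})$ defines an action of $\Aut(M/P_0)$ on $Y$. A substructure $P\supseteq P_0$ supports $y\in Y$ iff $\Aut(M/P)$ fixes $y$. Indeed, if $\Aut(M/P)$ fixes $y=\Phi(v,z,\tilde b)$, then $y$ is the common value of $\Phi(v,z,\tilde b')$ for all $b'$ of the same type as $b$ over the generators of $P$.

The set $Y(P)$ of elements of $Y$ supported by $P$ is wellorderable in $N$, and is therefore finite.

The next lemma is the purpose of the linking operators.

\begin{lemma}\label{operators}
Every $y\in Y$ is supported by a point extension of $P_0$.
\end{lemma}

\begin{proof}
Let $Q$ support $y$, and suppose that $Q\setminus P_0$ contains operators. Let $m$ be their largest stage. Those of stage $m$ must be among the generators of $Q$, so they are finitely many. Let $t$ be one of them. By induction it suffices to find a support $P\subseteq Q$ with $t\notin P$.

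Let $W$ be generated by $P_0$, the points of $Q$, the parameters of $t$, and the generators of $Q$ other than $t$. Then $t\notin W$. If $t$ is a comparison operator, put $Z=\{t\}$ and $P=W$. If $t$ is a linking operator, take $k$ such that $Z=Z^k(t)$ is an interval of $Q$ disjoint from $W$, and put $P=W\cup\bigcup_{i<k}Z_i(t)$. In both cases $P=Q\setminus Z$ is a substructure and $(P,Q)$ is a linking kind.

For each copy $P\cup Z'\subseteq M$ of $Q$ over $P$, let $y(Z')=g\cdot y$, where $g\in\Aut(M/P)$ maps $Z$ onto $Z'$. This does not depend on the choice of $g$. We show that all $y(Z')$ are equal, so that $P$ supports $y$.

(1) If $Z'<Z''$, then $y(Z')=y(Z'')$.\\
\emph{Proof}. In $Q$, replace $Z$ by $\omega$ consecutive copies, all acting on $\pt(Q)$ as $Z$ does, followed by an operator of kind $(P,Q)$ with these copies as its blocks. The result belongs to $\K$. So $M$ contains an operator $q$ of this kind over $P$. The sequence $(y(Z_i(q))\mid i<\omega)$ is definable from $\tilde M$, $z$, $\tilde q$ and an element of $V$, and hence lies in $N$. As $Y$ is \textsc{Dedekind} finite, $y(Z_i(q))=y(Z_j(q))$ for some $i<j$.

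Now $P\cup Z'\cup Z''$ and $P\cup Z_i(q)\cup Z_j(q)$ are substructures with the same points as $P$. They are isomorphic over $P$, since only the order relates different operators. The homogeneity of $M$ gives the claim. \emph{qed}(1)

Let $Z',Z''$ be arbitrary. Extend the substructure $P\cup Z'\cup Z''$ by a new copy $Z'''$ of $Z$ immediately after $\max(Z'\cup Z'')$. The result is in $\K$, so $Z'''$ can be found in $M$. By (1), $y(Z')=y(Z''')=y(Z'')$.
\end{proof}

\begin{lemma}\label{least}
Let $B,B'\subseteq M$ be point extensions of a substructure containing $P_0$. If both support $y\in Y$, then so does $P=B\cap B'$.
\end{lemma}

\begin{proof}
Let $b$ enumerate $B\setminus P$ increasingly. A \emph{copy} is a tuple $u=gb$ with $g\in\Aut(M/P)$, and we put $y(u)=g\cdot y$. Disjoint amalgamation over $B'$ gives $g\in\Aut(M/B')$ such that $b'=gb$ is disjoint from $b$. Then $y(b')=y(b)$. Let $W=\langle P,b,b'\rangle$.

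Call increasing tuples $u,v$ \emph{adjacent} if they are disjoint and
\[ \max(u_i,v_i)<\min(u_{i+1},v_{i+1})\quad\text{for all }i. \]
All cells below will be point extensions of $P$, and we picture their points as real numbers.

(1) If $u,v$ are adjacent copies, then $y(u)=y(v)$.\\
\emph{Proof}. Let $W_0=\langle P,u,v\rangle$. By adjacency, each gap of $\pt(P)\cup u$ meets the corresponding gap of $\pt(P)\cup v$ in a nonempty open interval. Using these intervals we can place isomorphic images $W_1,W_2$ of $W$ over $P$, in which $(b,b')$ becomes $(u,w)$ and $(v,w)$ respectively, such that
\[ W_0\cap W_1=P\cup u,\qquad W_0\cap W_2=P\cup v,\qquad W_1\cap W_2=P\cup w. \]
This is a complex. Embed a completion into $M$ over $W_0$. Then $y(u)=y(w)=y(v)$. \emph{qed}(1)

Now let $u,v$ be any copies. Subdivide the line segment from $u$ to $v$ finely and perturb the subdivision points. This yields a chain $u=u^0,u^1,\ldots,u^r=v$ of successively adjacent tuples, where the intermediate ones are disjoint from each other and from $\langle P,u,v\rangle$, and lie in the same gaps of $P$ as $b$. Give each $P\cup u^j$ the structure of $B$. Together with $\langle P,u,v\rangle$ these form a complex. Embed a completion into $M$ over $\langle P,u,v\rangle$. By (1), $y(u)=y(v)$.
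\end{proof}

For a weight $c$ on $P\subseteq M$ let $Y_c(M)$ be the union of the sets $Y_c(B)$ over all point extensions $B\subseteq M$ of $P$. We regard it as an element of $N$ by identifying $M$ with $\tilde M$. It is \textsc{Dedekind} finite in $N$ by Lemma \ref{points}.

\begin{lemma}\label{normal}
Let $P_0\subseteq P\subseteq M$ be a substructure. There are a weight $c\in V$ on $P$ and a bijection $Y\to Y_c(M)$ in $N$, definable from $\tilde M$, $z$, the generators of $P$ and an element of $V$, which maps $Y(B)$ onto $Y_c(B)$ for every point extension $B\subseteq M$ of $P$.
\end{lemma}

\begin{proof}
By Lemmas \ref{operators} and \ref{least}, every $y\in Y$ has a least support among the point extensions of $P$. Let $Y_E$ be the finite set of those $y$ for which this is $E$. Let $b_E$ list the generators of $P$ and then $\pt(E)$ increasingly.

Say that a finite sequence $(v_i\mid i<k)\in V$ \emph{fits} $E$ if $(\Phi(v_i,z,\tilde b_E)\mid i<k)$ enumerates $Y_E$ without repetitions. By Lemma \ref{types}, fitting depends only on the type of $E$ in $\Ext(P)$ and is definable in $V[z]$. In $V[z]$ choose a fitting sequence for each type. There are at most $\theta$ types and $\mathbb C_F$ is $<\theta^+$-closed, so the choice function lies in $V$. Let $c(E)$ be the length of the sequence chosen for $E$, and match $(E,i)$ with $\Phi(v_i,z,\tilde b_E)$.
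\end{proof}

\section{Wrapping up}

Part a) of Theorem \ref{main} and the preservation statements were obtained in and after Lemma \ref{points}. It remains to prove b) and c).

\begin{lemma}\label{compare}
In $N$, any two \textsc{Dedekind} finite sets $Y,Y'$ are comparable.
\end{lemma}

\begin{proof}
Take a code $z$ on $F$ from which both sets are definable, and let $P_0=\langle F\rangle$. By Lemma \ref{normal},
\[ \delta(B)=|Y'(B)|-|Y(B)| \]
is a function on $\Ext(P_0)$ which lies in $V$. Interchanging $Y$ and $Y'$ if necessary, either $\delta$ equals some $k\geqslant0$ almost everywhere, or $\delta$ tends to $+\infty$ along $\U_{P_0}$. Choose a point extension $P\subseteq M$ of $P_0$ with $\delta(P)=k$ in the first case and $\delta(P)\geqslant0$ in the second. Then the finite set $Y(P)$ injects into $Y'(P)$.

By Lemma \ref{normal} there are weights $c,d\in V$ on $P$ with $c(P)=d(P)=0$ such that, in $N$, the sets $Y\setminus Y(P)$ and $Y'\setminus Y'(P)$ are in bijection with $Y_c(M)$ and $Y_d(M)$, and
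\[ |Y_d(B)|-|Y_c(B)|=\delta(B)-\delta(P). \]
By coherence, $(P,c,d)$ is a comparison kind. Appending an operator of this kind with empty action to $P$ gives a member of $\K$, since $Y_c(P)=Y_d(P)=\emptyset$. So $M$ contains such an operator $s$ over $P$.

Each finite set of points lies in a substructure containing $s$, and $s$ is correct there. Hence the action of $s$ codes an injection $Y_c(M)\to Y_d(M)$. It is definable from $\tilde s$ and $\tilde M$, so it belongs to $N$. Thus $Y$ injects into $Y'$ in $N$.
\end{proof}

For each substructure $P\subseteq M$ form in $V$ the ultrapower of $(\omega,+,\cdot)$ by $\U_P$. By coherence these ultrapowers form a directed system of elementary embeddings. Its direct limit $\mathcal A$ is an elementary extension of $(\omega,+,\cdot)$.

\begin{lemma}
The \textsc{Dedekind} finite cardinals of $N$, with addition and multiplication, are isomorphic to $\mathcal A$.
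\end{lemma}

\begin{proof}
For a \textsc{Dedekind} finite $Y$ definable from a code $z$ on $F$, let $\#Y\in\mathcal A$ be the class of the function $B\mapsto|Y(B)|$ on $\Ext(\langle F\rangle)$. Suppose we pass to a code on a larger $F'$ from which $z$ is definable. By Lemmas \ref{normal} and \ref{points}, the elements of $Y$ then supported by a point extension $B'$ of $\langle F'\rangle$ are exactly those in the old set $Y(\langle F\rangle\cup\pt(B'))$. So $\#Y$ does not depend on the code.

The map $\#$ turns disjoint unions into sums and products into products, since this is true for each $B$. Let $f:Y\to Y'$ be an injection in $N$. Choose a code which defines $f$, $Y$, $Y'$ and, if $f$ is not onto, an element outside its range. Then $f$ maps $Y(B)$ into $Y'(B)$ for all $B$, and onto $Y'(B)$ precisely if $f$ is onto. By Lemma \ref{compare}, $\#$ therefore induces an order preserving embedding of the \textsc{Dedekind} finite cardinals into $\mathcal A$.

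To see that it is onto, let $h:\Ext(P)\to\omega$ be in $V$. By recursion on the number of points define integers $m(E)$ with
\[ h(B)=\sum_{P\subseteq E\subseteq B}m(E), \]
the sum ranging over substructures. Write $m=d-c$ with weights $c,d$. Then $\#Y_d(M)=\#Y_c(M)+[h]$. So $Y_c(M)$ injects into $Y_d(M)$ in $N$, and the complement of the range is sent to $[h]$ by $\#$.
\end{proof}

The finite cardinals correspond to the standard numbers, and $\#X$ is nonstandard. This completes the proof of Theorem \ref{main}.

\section{Discussion and Remarks}

The two clauses in Definition \ref{kinds} b) have separate roles. The independence property yields Lemma \ref{operators}: a \textsc{Dedekind} finite set cannot depend on any operators beyond those which define it. This is why $\omega$ stages provide all the comparisons that $N$ will ever need. The linking property yields Lemma \ref{completion}: on a finite set, infinitely many operators impose only finitely many requirements, and an ultrafilter can meet these together. This is why $X$ stays \textsc{Dedekind} finite.

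By Lemma \ref{normal}, every \textsc{Dedekind} finite set of $N$ injects into $[X]^{<\omega}\times\omega$. In particular it can be linearly ordered.

There is some freedom in the resulting model of arithmetic. Given a nonprincipal ultrafilter $U\in V$ on $\omega$, we may start Lemma \ref{ultra} at stage $0$ with the filters generated by the sets $\{B\mid|\pt(B)|\in S\}$ for $S\in U$. Then the ultrapower $(\omega^\omega/U)^V$ embeds elementarily into the \textsc{Dedekind} finite cardinals of $N$, with the class of the identity going to the cardinal of $X$.

\end{document}
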